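\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\PP{\mathbb P}
\def\p{\partial}
\def\dib{\bar\partial}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Testing families for maps into K\"ahler manifolds]{Testing families for maps into compact K\"ahler manifolds}
\author{Claude}
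\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a compact K\"ahler manifold without rational curves. A continuous map from a strip into $Y$ is holomorphic if it extends holomorphically inside every inscribed circle. A continuous map into $Y$ from the boundary of a strongly convex domain extends holomorphically to the domain if it does so on every complex line tangent to a fixed strongly convex subdomain. Both statements fail as soon as $Y$ contains a rational curve. This determines the compact K\"ahler targets for which the strip problem and the problem of Globevnik and Stout have a positive answer.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Some of the extension theorems for holomorphic functions remain true for maps into a compact K\"ahler manifold $Y$, on one condition: $Y$ must contain no rational curves, that is, every holomorphic map $\PP^1\to Y$ must be constant. The best known case is the Hartogs extension theorem, for which this was proved by Ivashkovich \cite{I87}. Another group of theorems recognizes a holomorphic function, or the boundary value of one, from the fact that it extends holomorphically inside each member of a small family of closed curves. We ask for which $Y$ these tests are still valid. To state the question we fix some terminology. We write $\D$ for the unit disc and $\Sigma$ for the strip $\{z\in\C:\ |\Im z|<1\}$. Strongly convex domains are bounded and have $C^\infty$ boundary.

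\begin{definition}
Let $\Omega$ be a Jordan domain in a complex line or in $\PP^1$. A continuous map $g:\p\Omega\to Y$ \emph{extends holomorphically} to $\Omega$ if it is the restriction of a continuous map $\overline\Omega\to Y$ which is holomorphic in $\Omega$. For $\Omega=\D$ such an extension is called a \emph{disc} with boundary $g$.
\end{definition}

The extension is unique, as one sees in a chart near a boundary point.

\begin{definition}
The circles $|z-t|=1$, $t\in\R$, are a \emph{testing family for $Y$} if every continuous map $\overline\Sigma\to Y$ which extends holomorphically inside each of them is holomorphic in $\Sigma$. Let $D\subset\C^n$ be a bounded convex domain. A family of complex lines $\ell$ meeting $D$ is a \emph{testing family for $Y$} if every continuous map $\p D\to Y$ which extends holomorphically to each slice $\ell\cap D$ has a continuous extension to $\overline D$, holomorphic in $D$.
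\end{definition}

For $Y=\C$ there is a large literature. The question about the circles is known as the strip problem. It was solved for real analytic functions in \cite{AG03,E01} and for continuous functions by Tumanov \cite{T04,T07}. Extensions with a pole at the center were studied in \cite{A11}. In several variables, Stout \cite{S77} proved that the family of all lines is testing, and by \cite{AS91} the lines meeting an open set are enough. Globevnik and Stout \cite{GS91} conjectured that the lines tangent to a convex subdomain suffice. We mention here the results of \cite{NR76} for concentric balls, of \cite{BTZ07} when the outer domain is a ball, of \cite{D99} when the slices are far from real analytic, and of \cite{A07} on real analytic data.

We know of no corresponding results for compact targets, apart from those obtained by lifting to a covering space. That method is not available, for example, for a K3 surface without curves, which is simply connected and has no nonconstant meromorphic functions. When $Y$ is projective one can pass to meromorphic functions, but for these the tests are false:

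\begin{example}\label{ex}
Let $\phi:\PP^1\to Y$ be holomorphic and not constant. The map $\phi(\bar z)$ is not holomorphic, although it extends from the circle $|z-t|=1$ as $\phi\bigl(t+\frac1{z-t}\bigr)$. On the unit sphere of $\C^2$ take $f(z)=\phi(\bar z_1)$. Write a line meeting the ball as $c+\tau e$, with $|e|=1$ and $c\perp e$. Then $f$ extends to the slice as
\[
\phi\Bigl(\bar c_1+\bar e_1\frac{1-|c|^2}{\tau}\Bigr).
\]
However $(z_2\p_{\bar z_1}-z_1\p_{\bar z_2})f\not\equiv0$, so $f$ has no holomorphic extension to the ball.
\end{example}

We prove that rational curves are the only obstruction.

\begin{theorem}\label{t1}
Let $Y$ be a compact K\"ahler manifold without rational curves and let $f:\overline\Sigma\to Y$ be continuous. If $f$ extends holomorphically inside the circle $|z-t|=1$ for every $t\in\R$, then $f$ is holomorphic in $\Sigma$.
\end{theorem}

\begin{theorem}\label{t2}
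Let $Y$ be a compact K\"ahler manifold without rational curves, let $D'\Subset D\subset\C^n$, $n\ge2$, be strongly convex domains, and let $f:\p D\to Y$ be continuous. If $f$ extends holomorphically to $\ell\cap D$ for every complex line $\ell$ tangent to $\p D'$, then $f$ has a continuous extension $\overline D\to Y$ which is holomorphic in $D$.
\end{theorem}

No bound on the area of the extensions is assumed, nor any regularity with respect to $t$ or $\ell$. The statements for functions correspond to the case in which $Y$ is an elliptic curve, and they are not used in the proofs. Together with Example \ref{ex} the theorems give

\begin{corollary}\label{c1}
For a compact K\"ahler manifold $Y$ the following are equivalent.
\begin{enumerate}
\item $Y$ contains no rational curves.
\item The circles inscribed in $\Sigma$ are a testing family for $Y$.
\item For all strongly convex $D'\Subset D\subset\C^n$, $n\ge2$, the lines tangent to $\p D'$ are a testing family for $Y$.
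\item The lines meeting the unit ball of $\C^2$ are a testing family for $Y$.
\end{enumerate}
\end{corollary}

In both proofs we fix a point $z$ and consider the loop in $Y$ formed by the values at $z$ of the given extensions. We fill this loop with a disc by moving $z$ away from a position where the loop is constant. The use of integrals along such loops is due to Lewy \cite{L56}. For functions it was applied in \cite{T07} to the complexified circles of \cite{AG03}. In section \ref{S2} we show that the extensions depend continuously on the parameter and that the existence of a disc is a closed condition along paths. Section \ref{S3} collects the tools that make it an open condition. Theorem \ref{t1} is proved in section \ref{S4}. Sections \ref{S5} and \ref{S6} contain the proof of Theorem \ref{t2}. As in \cite{D99}, a failure of the conclusion would give a meromorphic continuation of $\bar z$ along the slices, and this is what we rule out.

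\section{Reduction to a continuous family of discs}\label{S2}

From now on $Y$ is a compact K\"ahler manifold without rational curves, $\omega$ is its K\"ahler form and $\dist$ is its distance. We put $d^c=i(\dib-\p)$ and write $dA$ for the area element of $\C$. Two continuous maps $u,h:\overline\D\to Y$ which agree on $\p\D$ define a map from the sphere into $Y$, with $u$ on the positively oriented hemisphere. We denote by $I(u,h)$ the value of the class $[\omega]$ on this sphere. These numbers belong to a fixed countable set.

\subsection{An estimate for the area}
A disc with continuous boundary can have infinite area. We bound only the part of it which is far from a reference map.

\begin{lemma}\label{area}
Let $h_j:\overline\D\to Y$ be continuous maps converging uniformly to $h$. Let $u_j$ be discs with $u_j=h_j$ on $\p\D$ and $\sup_jI(u_j,h_j)<\infty$. For every small $\eps>0$ there are a smooth map $k:\overline\D\to Y$ and a constant $C_\eps$ such that $\dist(k,h)<\eps$ and, for large $j$,
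\begin{equation}\label{e-area}
\int_{\{\dist(k,u_j)\ge\eps\}}u_j^*\omega\le C_\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $N=\{(x,y)\in Y\times Y:\ \dist(x,y)<r_0\}$ with $r_0$ small. There is a smooth function $\varrho$ on $N$, comparable to $\dist(x,y)^2$, with $d_yd^c_y\varrho=\omega_y$. Indeed, for $x$ in a chart we subtract from a local potential of $\omega$ the pluriharmonic part of its second order Taylor polynomial at $x$, and we patch these functions by a partition of unity in $x$.

The form $\omega_y-\omega_x$ is exact on $N$, because $N$ retracts onto the diagonal. On each ball $\{x=\mathrm{const}\}$, a primitive differs from $d^c_y\varrho$ by the differential of a unique function $g(x,\cdot)$ with $g(x,x)=0$, and $g$ is smooth. Subtracting $dg$ we obtain a primitive
\[
\vartheta=d^c_y\varrho+\vartheta',\qquad d\vartheta=\omega_y-\omega_x,
\]
where $\vartheta'$ contains only differentials of the variables $x$.

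Let $\eps<r_0/2$. Choose $0<\delta<\eps$ and a smooth nondecreasing function $\chi$ such that $\chi(\varrho)=0$ for $\dist(x,y)\le\delta$ and $\chi(\varrho)=1$ for $\dist(x,y)\ge\eps$. Put $\Theta=d(\chi(\varrho)\vartheta)$ on $N$ and $\Theta=\omega_y-\omega_x$ elsewhere. This form is closed and cohomologous to $\omega_y-\omega_x$. Take a smooth $k$ with $\dist(k,h)<\delta/2$. For large $j$ the maps $(k,u_j)$ and $(k,h_j)$ define a sphere in $Y\times Y$. Its second half lies in $\{\dist<\delta\}$, where $\Theta=0$, and its first projection is null homotopic. Hence $(k,u_j)^*\Theta$ has compact support in $\D$ and
\[
\int_\D(k,u_j)^*\Theta=I(u_j,h_j).
\]
On $N$ we have $\Theta=\chi(\varrho)(\omega_y-\omega_x)+\chi'(\varrho)\,d\varrho\wedge\vartheta$. Let $\lambda=(k,u_j)^*d_y\varrho$. Since $u_j$ is holomorphic, $d_y\varrho\wedge d^c_y\varrho$ pulls back to $|\lambda|^2dA$, and the pull back of $d^c_y\varrho$ has norm $|\lambda|$. The pull backs of $d_x\varrho$ and $\vartheta'$ are bounded in terms of $k$. So, on the support of $\chi'(\varrho)$,
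\[
(k,u_j)^*(d\varrho\wedge\vartheta)\ge(|\lambda|^2-C|\lambda|-C)\,dA\ge-C'dA,
\]
with constants independent of $j$. As $k^*\omega$ is bounded, \eqref{e-area} follows.
\end{proof}

\begin{proposition}\label{compact}
Under the hypotheses of Lemma \ref{area}, the discs $u_j$ converge uniformly on $\overline\D$ to a disc with boundary $h|_{\p\D}$.
\end{proposition}

\begin{proof}
We first prove that
\begin{equation}\label{e-bloch}
\sup_j\ \sup_{\zeta\in\D}\ (1-|\zeta|^2)|u_j'(\zeta)|<\infty .
\end{equation}
For each $j$ the function $(1-|\zeta|^2)|u_j'|$ tends to $0$ at $\p\D$ by the Cauchy estimates, so it has a maximum $R_j$ at some point $\zeta_j$. Suppose that $R_j\to\infty$ and $\zeta_j\to\zeta_0$ along a subsequence. Let $\phi_j$ be an automorphism of $\D$ with $\phi_j(0)=\zeta_j$. As in Brody's lemma \cite{Br78}, a subsequence of $u_j(\phi_j(\zeta/R_j))$ converges to a nonconstant holomorphic map $\psi:\C\to Y$. Fix $\eps$ and $k$ as in Lemma \ref{area}. The part of $\psi$ outside the closed ball of radius $\eps$ about $k(\zeta_0)$ has finite area. Let $\varphi$ be a smooth function on $Y$ with $dd^c\varphi=\omega$ on this ball. Then $\psi^*(\omega-dd^c\varphi)$ is integrable and $\varphi\circ\psi$ is bounded, so Jensen's formula gives
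\[
\int_1^r\frac{ds}s\int_{|\zeta|<s}\psi^*\omega=O(\log r).
\]
Thus $\psi$ has finite area. By Bishop's theorem \cite{Bi64} its graph has analytic closure in $\PP^1\times Y$, so $\psi$ extends to a rational curve. This contradiction proves \eqref{e-bloch}.

Next let $\zeta_j\in\D$ tend to $\zeta_0\in\p\D$. We claim that $u_j(\zeta_j)\to h(\zeta_0)$. With $\phi_j$ as before, we may assume by \eqref{e-bloch} that $u_j\circ\phi_j$ converges to a holomorphic map $\psi:\D\to Y$, which is Lipschitz for the Poincar\'e metric. Note that $\phi_j\to\zeta_0$ locally uniformly. Given $\eps$, the functions $g_j=\max(\dist(k,u_j)-\eps,0)$ have compact support in $\D$ for large $j$, and their Dirichlet integrals are bounded by \eqref{e-area}. Hardy's inequality
\[
\int_\D\frac{g_j^2}{(1-|\zeta|^2)^2}\,dA\le\int_\D|\nabla g_j|^2\,dA
\]
bounds them in $L^2$ for the invariant area. By Fatou's lemma the limit of $g_j\circ\phi_j$, which is $\max(\dist(k(\zeta_0),\psi)-\eps,0)$, is square integrable for the invariant area. Being also Lipschitz for the Poincar\'e metric, it tends to $0$ at $\p\D$. Since $\eps$ is arbitrary, $\psi$ tends to $h(\zeta_0)$ at $\p\D$. By uniqueness $\psi$ is constant, and the claim follows.

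The claim applies to every subsequence. Together with \eqref{e-bloch} it shows that every subsequence of $u_j$ has a further subsequence converging uniformly on $\overline\D$. All the limits have boundary $h|_{\p\D}$, so they coincide.
\end{proof}

\subsection{Behavior of the discs along a path}

\begin{proposition}\label{path}
Let $\gamma_t:\p\D\to Y$, $0\le t\le1$, be a continuous family of loops. If $\gamma_t$ is the boundary of a disc $u_t$ for every $t<1$, then $\gamma_1$ is the boundary of a disc $u_1$, and $t\mapsto u_t$ is continuous on $[0,1]$ for the uniform topology.
\end{proposition}

\begin{proof}
Put $h_t(re^{i\theta})=u_0(2re^{i\theta})$ for $r\le\frac12$ and $h_t(re^{i\theta})=\gamma_{(2r-1)t}(e^{i\theta})$ for $r\ge\frac12$. Let $I(t)=I(u_t,h_t)$. Suppose that $t_j\to t<1$ and $I(t_j)=c$ for all $j$. By Proposition \ref{compact} and uniqueness, $u_{t_j}\to u_t$ uniformly. Uniformly close spheres are homotopic, so $I(t)=c$. The level sets of $I$ are therefore closed in $[0,1)$, and there are countably many of them. By Sierpi\'nski's theorem \cite{S18}, a compact interval has no nontrivial partition into countably many closed sets. So $I$ is constant on $[0,1)$, and Proposition \ref{compact} gives both conclusions.
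\end{proof}

\begin{remark}\label{rado}
We shall apply this to Jordan domains whose boundaries have parametrizations depending continuously on a parameter. By Rad\'o's theorem \cite[Theorem 2.11]{Po92} their Riemann maps can be chosen continuous in the parameter, uniformly on $\overline\D$, so Proposition \ref{path} holds for them as well. If the parameter varies in a manifold, possibly with boundary, and all the loops extend, then the extensions are jointly continuous. Indeed, a tail of any convergent sequence of parameters lies on a path ending at the limit.
\end{remark}

\section{Moments and CR functions}\label{S3}

The following is a special case of \cite[Theorem 3.1]{P13}; see also \cite{FFW20}. The local approximability required there follows from Mergelyan's theorem.

\begin{theorem}[Poletsky]\label{poletsky}
Let $\Omega\Subset\C$ be a Jordan domain and let $u:\overline\Omega\to Y$ be continuous and holomorphic in $\Omega$. Then the graph of $u$ has a Stein open neighborhood in $\C\times Y$.
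\end{theorem}

Near a given disc, this turns the existence of an extension into a linear condition.

\begin{lemma}\label{moments}
Let $U\subset\C\times Y$ be open and Stein, and let $\Psi:U\to\C^N$ be a proper holomorphic embedding. Let $\Omega\Subset\C$ be a Jordan domain with piecewise smooth boundary, and let $g:\p\Omega\to Y$ be a continuous map with graph in $U$. Then $g$ has a holomorphic extension with graph in $U$ if and only if
\begin{equation}\label{e-mom}
\int_{\p\Omega}\Psi(\eta,g(\eta))\,\eta^k\,d\eta=0\qquad\text{for all }k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
It is classical that \eqref{e-mom} holds if and only if $\Psi(\eta,g(\eta))$ has a holomorphic extension $H:\overline\Omega\to\C^N$. The manifold $\Psi(U)$ is defined by entire equations, and it contains $H(\p\Omega)$, so it contains $H(\overline\Omega)$. The first component of $\Psi^{-1}\circ H$ equals $\eta$ on the boundary, hence everywhere. The second component extends $g$.
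\end{proof}

We call the integrals \eqref{e-mom} the \emph{moments} of $g$. We also need the following extension theorem \cite{BP82}, which applies to continuous CR functions by the approximation theorem of \cite{BT81}.

\begin{theorem}[Boggess--Polking]\label{bp}
Let $M\subset\C^m$ be a smooth generic submanifold. If the convex hull of the image of the Levi form at $p\in M$ is the whole normal space, then every continuous CR function near $p$ extends holomorphically to a neighborhood of $p$.
\end{theorem}

The last two tools concern functions which vanish outside a strongly convex domain $K\subset\C^2$.

\begin{remark}\label{across}
Suppose that continuous functions vanish outside a smooth domain and satisfy inside it a first order equation with constant coefficients and bounded right hand side. Then the equation holds across the boundary in the sense of distributions, with the right hand side extended by zero. To see this, multiply the test function by a cutoff which passes from $0$ to $1$ in a boundary layer of width $\eps$. The error is bounded by a constant times the supremum of the functions in that layer.
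\end{remark}

\begin{lemma}\label{support}
Let $0\in\p K$ and $K\subset\{\Re z_1<0\}$. Let $c_0,c_1,\dots$ be continuous functions on a common neighborhood of $0$, which vanish outside $K$ and satisfy
\begin{equation}\label{e-chain}
\p_{\bar z_1}c_k+\p_{\bar z_2}c_{k+1}=0,\qquad k\ge0,
\end{equation}
in the sense of distributions. Then they all vanish on a common neighborhood of $0$.
\end{lemma}

\begin{proof}
We use the induction in Strichartz's proof of the support theorem for the Radon transform \cite{St82}. By strong convexity there is a small bidisc $|z_1|<r_1$, $|z_2|<r_2$ in which $K$ lies in $\{|z_2|<r_2/2\}$. Put
\[
J_k^{ij}(z_1)=\int_{|z_2|<r_2}c_k\,z_2^i\bar z_2^j\,dA(z_2).
\]
By \eqref{e-chain} we have $\p_{\bar z_1}J^{i0}_k=0$ and $\p_{\bar z_1}J^{ij}_k=jJ^{i,j-1}_{k+1}$. All these functions vanish for $\Re z_1>0$. By induction on $j$ they are holomorphic, and hence zero, for $|z_1|<r_1$. The Weierstrass approximation theorem concludes the proof.
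\end{proof}

\begin{lemma}\label{dbar}
Let $\theta$ be a continuous $(0,1)$-form near $p\in\p K$, which vanishes outside $K$ and is smooth and $\dib$-closed in $K$. In a ball about $p$ there is a continuous function $v$, vanishing outside $K$, with $\dib v=\theta$. On each complex line meeting $K$ we have locally $v=O(\delta)$, where $\delta$ is the distance to $\p K$ measured in the line.
\end{lemma}

\begin{proof}
By Remark \ref{across}, $\theta$ is closed near $p$. Let $\dib v=\theta$. By elliptic regularity $v$ is continuous, and smooth in $K$. It is holomorphic outside $\overline K$, and by the Hartogs--Levi theorem this holomorphic function extends across $p$. We subtract the extension from $v$.

Let $\tau$ be an isometric coordinate on the line. After multiplication by a cutoff, $v$ is the Cauchy transform of the bounded function $g=\p_{\bar\tau}v$, whose support is in $\overline K$. For $\tau\in K$ let $\tau^*$ be its reflection in the nearest boundary point, so that $|\tau^*-\tau|=2\delta$. Since $v$ and $\p_\tau v$ vanish at $\tau^*$,
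\[
v(\tau)=\frac1\pi\int\frac{(\tau^*-\tau)^2\,g(\sigma)}{(\tau-\sigma)(\tau^*-\sigma)^2}\,dA(\sigma).
\]
On $\overline K$ we have $4|\tau^*-\sigma|\ge\delta+|\tau-\sigma|$, so the integral is $O(\delta)$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{S4}

Let $F(z,t)$, $|z-t|\le1$, be the given extensions. By Proposition \ref{path}, $F$ is continuous. Put
\[
w(z,t)=t+\frac1{z-t},\qquad\Gamma_z=\{w(z,t):\ t\in\R,\ |z-t|\le1\}\subset\PP^1 .
\]
For $z\in\Sigma$ the point $\zeta=z-t$ describes a horizontal chord of $\D$, and $w=z-\zeta+1/\zeta$. This function of $\zeta$ maps $\D$ conformally onto the complement of the segment $z+[-2i,2i]$. It sends both ends of the chord to the point $\bar z$ of that segment. Thus $\Gamma_z$ is a piecewise smooth Jordan curve, depending continuously on $z$. Let $\Omega^+_z$ and $\Omega^-_z$ be the components of its complement which contain the images of the parts of $\D$ above and below the chord. As $\zeta=0$ goes to $\infty$, the domain $\Omega_z^\pm$ is bounded when $\pm\Im z>0$. Since $F(z,t)=f(z)$ at both ends of the chord, $g_z(w(z,t))=F(z,t)$ defines a continuous map $g_z:\Gamma_z\to Y$.

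\begin{proposition}\label{strip}
For every $z\in\Sigma$ the map $g_z$ extends holomorphically to $\Omega^+_z$ and to $\Omega^-_z$.
\end{proposition}

\begin{proof}
We treat $\Omega_z^+$ in three steps. For $\Omega_z^-$ one starts from the lower side of the strip.

\subsubsection*{Step 1. The moments are holomorphic}
Let $V\subset\Sigma$ be open. Let $\eta$ be a M\"obius function of $w$ and let $U,\Psi$ be as in Lemma \ref{moments}. Suppose that for $z\in V$ the function $\eta$ is finite on $\Gamma_z$ and $(\eta,g_z)$ takes values in $U$. The moments are
\[
c_k(z)=\int_{\{t:\ |z-t|\le1\}}H\,\p_t\eta\,dt,\qquad H=\Psi(\eta,F)\eta^k .
\]
They are continuous, and the integrand is holomorphic in $z$ for fixed $t$. For $\chi\in C_0^\infty(V)$, Stokes' formula on each disc $|z-t|\le1$ gives
\[
2i\int c_k\,\p_{\bar z}\chi\,dA=\int dt\oint_{|z-t|=1}\chi H\,\p_t\eta\,dz=\int_T\chi H\,d\eta\wedge dz,
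\]
where $T$ is the cylinder $\{(z,t):\ z=t+e^{i\theta}\}$. On $T$ we have $w=\bar z$ and $F=f(z)$, so the last integrand is the pull back of a form on $\Sigma$. The projection $T\to\overline\Sigma$ has Jacobian $\cos\theta$, so it covers $\Sigma$ twice with opposite orientations. The integral vanishes and $c_k$ is holomorphic.

\subsubsection*{Step 2. Points near the upper side}
Let $\Im z_0=1$. Take $\eta=w$ and $U=\C\times Y_0$, where $Y_0$ is a coordinate ball about $f(z_0)$. Step 1 applies for $z\in\Sigma$ near $z_0$. The length of $\Gamma_z$ tends to $0$ as $\Im z\to1$. Hence the $c_k$ have zero boundary values on a segment, and they vanish identically. By Lemma \ref{moments}, $g_z$ extends to $\Omega^+_z$ for $z$ near $z_0$.

\subsubsection*{Step 3. Continuation along a vertical segment}
Let $z_0\in\Sigma$ and suppose that $g_z$ extends to $\Omega_z^+$ for all $z\in\Sigma$ vertically above $z_0$. By Proposition \ref{path}, $g_{z_0}$ extends too. Choose $\eta$ finite on $\overline{\Omega^+_{z_0}}$, and let $U$ be a Stein neighborhood of the graph of this extension. By the continuity in Proposition \ref{path}, $U$ contains the graphs of the extensions for $z$ on a short segment above $z_0$. The moments vanish on this segment, so by Step 1 they vanish on a disc about $z_0$. By Lemma \ref{moments}, $g_z$ extends for $z$ in this disc. Therefore the extension found in Step 2 persists along the whole vertical segment in $\Sigma$.
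\end{proof}

By Morera's theorem the two extensions of $g_z$ form a holomorphic map $\PP^1\to Y$, which must be constant. Hence $F(z,t)=f(z)$ whenever $|z-t|<1$, and Theorem \ref{t1} is proved.

\section{Extension to the lines which meet the inner domain}\label{S5}

In this section $n=2$, the hypotheses of Theorem \ref{t2} hold, and $W=D\setminus\overline{D'}$. We write non-vertical lines as $z_2=az_1+b$. Let $\Lambda$ be the set of lines tangent to $\p D'$. For $z\notin\overline{D'}$ we identify the pencil of lines through $z$ with $\PP^1$, and we put
\[
\Gamma_z=\{\ell\ni z:\ \ell\in\Lambda\},\qquad\Delta_z=\{\ell\ni z:\ \ell\cap D'\ne\emptyset\}.
\]
We give the pencil the \emph{conjugate} complex structure, so that $\bar a$ is a holomorphic coordinate, and we orient $\Gamma_z$ as the boundary of $\Delta_z$.

\begin{lemma}
$\Lambda$ is a smooth compact $3$-manifold. The set $\Gamma_z$ is a smooth Jordan curve, which bounds $\Delta_z$ and depends smoothly on $z$. As $z\to p\in\p D'$, it shrinks to the tangent line $\ell_p$ at $p$.
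\end{lemma}

\begin{proof}
Let $\rho$ be a defining function of $D'$ with positive definite Hessian near $\p D'$. For $\ell$ near $\ell_p$, the minimum $\rho^*(\ell)$ of $\rho|_\ell$ near $p$ is smooth in $\ell$. It is negative if $\ell$ meets $D'$, zero on $\Lambda$, and positive otherwise. If $\ell_p$ is not vertical, then at $\ell_p$
\[
d\rho^*=2\Re\bigl(\rho_{z_2}(p)(p_1\,da+db)\bigr),\qquad\rho_{z_2}(p)\neq0 .
\]
On the pencil through $z$ we have $db=-z_1da$, and $da=0$ if $z$ is at infinity. So $\Lambda$ is transverse to the pencil through any $z\in\PP^2\setminus\overline{D'}$, and the $\Gamma_z$ form a locally trivial bundle over this connected set. For $z$ at infinity, $\Gamma_z$ is the boundary of a linear image of $D'$, hence a Jordan curve. The last assertion holds because $\ell_p$ is the only line of $\Lambda$ through $p$.
\end{proof}

\begin{lemma}\label{transport}
Let $V\subset W$ be open, and suppose that $\Gamma_z$ contains no vertical line for $z\in V$. Let $H(z,\ell)$ be continuous for $z\in V$, $\ell\in\Gamma_z$, and holomorphic in $z\in\ell\cap V$ for each $\ell$. Then, in the sense of distributions,
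\[
\p_{\bar z_1}\int_{\Gamma_z}H\,d\bar a+\p_{\bar z_2}\int_{\Gamma_z}H\,\bar a\,d\bar a=0 .
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(V)$. On the $5$-manifold $\{(z,\ell):\ z\in V,\ \ell\in\Gamma_z\}$ we integrate the form
\[
H\,d\chi\wedge dz_1\wedge dz_2\wedge d\bar a\wedge d\bar b
\]
in two ways. In the coordinates $(z_1,\ell)\in\C\times\Lambda$ it equals
\[
H\,\p_{\bar z_1}(\chi|_\ell)\,d\bar z_1\wedge dz_1\wedge(z_1da+db)\wedge d\bar a\wedge d\bar b .
\]
Since $H$ and $z_1H$ are holomorphic on each line, the integral is zero. On the other hand $d\bar a\wedge d\bar b=d\bar a\wedge(d\bar z_2-\bar a\,d\bar z_1)$. So up to sign the form equals
\[
H\,(\chi_{\bar z_1}+\bar a\chi_{\bar z_2})\,dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2\wedge d\bar a,
\]
and integrating first over $\Gamma_z$ gives the statement.
\end{proof}

For $\ell\in\Lambda$ and $z\in\ell\cap\overline D$, let $F(z,\ell)$ be the value at $z$ of the given extension. By Remark \ref{rado}, $F$ is continuous.

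\begin{proposition}\label{fill}
For every $z\in\overline D\setminus\overline{D'}$ the map $F(z,\cdot)$ extends holomorphically from $\Gamma_z$ to $\Delta_z$. The extension, still denoted by $F$, is continuous and has the following properties.
\begin{enumerate}
\item For every line $\ell$ meeting $D'$, the map $F(\cdot,\ell)$ is holomorphic on $\ell\cap W$.
\item $F$ is real analytic for $z\in W$, $\ell\in\Delta_z$.
\item As $z\to p\in\p D\cup\p D'$, the map $F(z,\cdot)$ converges uniformly to a constant which depends only on $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $z$ \emph{good} if $F(z,\cdot)$ extends. Points of $\p D$ are good, because there $F(z,\cdot)=f(z)$. There are three steps.

\subsubsection*{Step 1. Points near $\p D$}
Let $p\in\p D$, and choose coordinates with $p=0$ and $D\subset\{\Re z_1<0\}$. For $z$ near $0$ the vertical line through $z$ misses $\overline{D'}$, so $\Delta_z$ is bounded in the $\bar a$-plane. Take $U=\C\times Y_0$, where $Y_0$ is a coordinate ball about $f(p)$, and consider the moments
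\begin{equation}\label{e-ck}
c_k(z)=\int_{\Gamma_z}\Psi(\bar a,F(z,\ell))\,\bar a^k\,d\bar a .
\end{equation}
Since $\bar a$ is constant on each line, the integrand is holomorphic along the lines. By Lemma \ref{transport} the $c_k$ satisfy \eqref{e-chain} in $D$. They vanish on $\p D$, and we extend them by zero. Remark \ref{across} and Lemma \ref{support} show that they vanish near $p$. By Lemma \ref{moments} all points near $p$ are good.

\subsubsection*{Step 2. All points are good}
Suppose that $z_*\in W$ is not good. Choose a closed ball which contains $\overline{D'}$ but not $z_*$. Let $K$ be the smallest concentric open ball whose closure contains all the points that are not good. Then $\overline{D'}\subset K$, and some $z_0\in\p K$ lies in the closure of the set of such points. By Step 1, $z_0\in W$. Choose coordinates with $z_0=0$ and $K\subset\{\Re z_1<0\}$. Again $\Delta_z$ is bounded for $z$ near $z_0$.

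The points near $z_0$ outside $\overline K$ are good, so $z_0$ is good by Proposition \ref{path}. Let $U$ be a Stein neighborhood of the graph of its extension, and define $c_k$ near $z_0$ by \eqref{e-ck}. A tail of any sequence tending to $z_0$ from outside $\overline K$ lies on a path which stays outside $\overline K$ until it ends at $z_0$. Thus Proposition \ref{path} shows that $U$ contains the graphs of the extensions for all $z\notin\overline K$ near $z_0$. So the $c_k$ vanish outside $K$, and they satisfy \eqref{e-chain}. By Lemmas \ref{support} and \ref{moments} all points near $z_0$ are good, a contradiction.

\subsubsection*{Step 3. Properties of the extension}
Continuity follows from Remark \ref{rado}, and it gives (3) on $\p D$. If $z$ tends to $p\in\p D'$ along a path, the loops $F(z,\cdot)|_{\Gamma_z}$ converge uniformly to the constant $F(p,\ell_p)$. We compose them with Riemann maps of $\Delta_z$ and apply Proposition \ref{path}, with $\gamma_1$ constant. This gives (3) on $\p D'$.

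To prove (1), fix $z_0\in W$ and coordinates in which $\Delta_{z_0}$ is bounded. Take $U$ and $\Psi$ for the graph at $z_0$, and put $H=\Psi(\bar a,F)$. Let $\alpha$ be the $\bar a$-coordinate of a point of $\Delta_{z_0}$. For $z$ near $z_0$, the value of $H$ at $\bar a=\alpha$ is
\[
H_\alpha(z)=\frac1{2\pi i}\int_{\Gamma_z}\frac{H\,d\bar a}{\bar a-\alpha}.
\]
Apply Lemma \ref{transport} to $H/(\bar a-\alpha)$ and use $\int_{\Gamma_z}H\,d\bar a=0$. We get $(\p_{\bar z_1}+\alpha\p_{\bar z_2})H_\alpha=0$, which is (1).

Finally, the map $(z,\ell)\mapsto(z,\bar a,\bar b)$ identifies the pairs with $\ell\in\Delta_z$ not vertical with an open part of
\[
M=\{(z,\alpha,\beta)\in\C^4:\ \Re(z_2-\beta)=\Re(\bar\alpha z_1),\ \Im(z_2+\beta)=\Im(\bar\alpha z_1)\}.
\]
This is a generic quadric of codimension two, and its Levi form $(z_1,\alpha)\mapsto\bar\alpha z_1\in\C\simeq\R^2$ is onto. In the coordinates $(z,a)$ its CR vector fields are $\p_a$ and $\p_{\bar z_1}+\bar a\p_{\bar z_2}$. In a chart of $Y$ both annihilate $F$, so (2) follows from Theorem \ref{bp}.
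\end{proof}

It remains to prove that $F$ does not depend on $\ell$. For $z\in W$ and $\bar w\in D'$, let $u(z,w)$ be the value of $F(z,\cdot)$ at the line joining $z$ and $\bar w$, and put $\xi=\bar z-w$. This line has $\bar a=\xi_2/\xi_1$. Hence $u$ is holomorphic in $w$ and $\sum\xi_j\p_{w_j}u=0$. By Proposition \ref{fill}(1) we also have $Xu=0$, where $X=\sum\xi_j\p_{\bar z_j}$. So there are real analytic sections $P$ and $R$ of $u^*T^{1,0}Y$ such that
\begin{equation}\label{e-PR}
(\p_{w_1}u,\p_{w_2}u)=(\xi_2P,-\xi_1P),\qquad(\p_{\bar z_1}u,\p_{\bar z_2}u)=(\xi_2R,-\xi_1R).
\end{equation}
In a chart of $Y$, the equality of the mixed derivatives of $u$ gives
\begin{equation}\label{e-rel}
P_{\bar z_j}=R_{w_j},\qquad\sum_j\xi_jP_{w_j}=2P,\qquad XP=R-P,\qquad XR=-2R .
\end{equation}

Fix $q\in D'$ and take $w=\bar q$. On a line $z=q+\tau(1,a)$ we have $X=\bar\tau\p_{\bar\tau}$. By \eqref{e-rel},
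\begin{equation}\label{e-EB}
E=\bar\tau^2R\qquad\text{and}\qquad B=\bar\tau(P+R)
\end{equation}
are holomorphic sections on the annulus $\ell\cap W$. By \eqref{e-PR},
\begin{equation}\label{e-G}
G:=\p_{\bar a}F=\bar\tau^2P=\bar\tau B-E,
\end{equation}
where the derivative is taken with $z$ fixed. By Proposition \ref{fill}(3) and the Cauchy estimates, $G$ tends to $0$ at both boundary curves of the annulus.

\begin{proposition}\label{zeros}
Let $w=\bar q$ with $q\in D'$. At every point of $W$ the vectors $P$ and $R$ are linearly dependent, and $R=0$ implies $P=0$.
\end{proposition}

\begin{proof}
We prove an identity near $\p D$ and then continue it inward. In a chart of $Y$ put $\theta=\sum_jP_{w_j}d\bar z_j$. This vector valued form is $\dib$-closed, because $\p_{\bar z_i}P_{w_j}=R_{w_iw_j}$ is symmetric in $i$ and $j$.

\subsubsection*{Step 1. An identity near $\p D$}
Let $p\in\p D$ and use a chart at $f(p)$. By Proposition \ref{fill}(3) and the Cauchy estimates in $w$, both $P$ and $\theta$ tend to $0$ at $\p D$. Let $v$ be the solution of $\dib v=\theta$ given by Lemma \ref{dbar}. By \eqref{e-rel}, $Xv=2P$. For a linear form $\lambda$ put
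\[
\Phi=\lambda(v)\lambda(R)-\lambda(P)^2 .
\]
Then \eqref{e-rel} gives $X\Phi=-2\Phi$. So $\bar\tau^2\Phi$ is holomorphic on each line through $q$, in the part of $D$ near $p$. We may assume that these lines are not vertical.

Let $\tau_0$ be a point of such a line at distance $\delta$ from the boundary of the slice. By \eqref{e-G},
\[
\oint_{|\tau-\tau_0|=\delta/2}G\,d\tau=2\pi i\,\frac{\delta^2}4\,B(\tau_0).
\]
Since $G\to0$, we get $B=o(1/\delta)$, and so $R=o(1/\delta)$. As $v=O(\delta)$ and $P\to0$, the function $\Phi$ tends to $0$ on an arc of the boundary. Hence $\Phi=0$ near $p$, for every $\lambda$. It follows that, near $p$, $P=0$ where $R=0$, while
\begin{equation}\label{e-s}
P=sR,\qquad v=s^2R\qquad\text{where }R\ne0,
\end{equation}
for a scalar function $s$.

\subsubsection*{Step 2. Continuation to $W$}
The set $W$ is connected. If $R\equiv0$, then $P\equiv0$ by Step 1 and real analyticity, and we are done. Otherwise $\{R\ne0\}$ is dense in $W$. The identity $P\wedge R=0$ continues to $W$. So $P=sR$ on $\{R\neq0\}$, and near every point of $W$ the function $s$ is a quotient of real analytic functions.

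Under a change of chart $y\mapsto\phi(y)$, each of the forms $\dib(s^2R)$ and $\theta$ is multiplied by $\phi'$ and acquires an additional term. By \eqref{e-PR} this term is $\phi''(P,P)(\xi_2\,d\bar z_1-\xi_1\,d\bar z_2)$ in both cases. So their difference is globally defined, with coefficients which are locally quotients of real analytic functions. It vanishes near $\p D$ by \eqref{e-s}. Therefore
\[
\dib(s^2R)=\theta\qquad\text{on }\{R\ne0\}.
\]

\subsubsection*{Step 3. Absence of poles}
Let $Q$ be the set of points of $W$ near which $s^2R$ is unbounded. Near any point of $W$ solve $\dib v=\theta$. The solution is real analytic. The components of $s^2R-v$ are quotients of real analytic functions and are annihilated by $\dib$. Their complexifications do not depend on $\bar z$, so they are meromorphic functions of $z$. Locally $Q$ is the union of their polar sets. Thus $Q$ is either empty or a closed complex curve in $W$, and by \eqref{e-s} it avoids a neighborhood of $\p D$.

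Suppose that $z_*\in Q$. Choose a closed ball, with center $c$, which contains $\overline{D'}$ but not $z_*$. The function $|z-c|^2$ then attains its maximum over $Q$ at a point of $Q$. This is impossible for a strictly plurisubharmonic function on a complex curve. So $Q$ is empty. This means that $|P|^2\le C|R|$ locally on $\{R\neq0\}$, with $C$ uniform near each point of $W$. By density the inequality holds everywhere, and the proposition follows.
\end{proof}

\section{End of the proof of Theorem \ref{t2}}\label{S6}

The last ingredient is a fact in one variable.

\begin{lemma}\label{annulus}
Let $\Omega'\Subset\Omega\Subset\C$ be smooth convex domains with $0\in\Omega'$. No bounded holomorphic function on $\Omega\setminus\overline{\Omega'}$ has nontangential limit $1/\bar\tau$ at almost every point $\tau$ of $\p\Omega\cup\p\Omega'$.
\end{lemma}

\begin{proof}
Such a function $\sigma$ would be the Poisson integral of its boundary values, hence continuous up to the boundary. Take $\tau_0\in\Omega\setminus\overline{\Omega'}$. On the boundary $\sigma-1/\bar\tau_0=(\bar\tau_0-\bar\tau)/(\bar\tau\bar\tau_0)$. Along the oriented boundary the numerator has winding number $-1$ and the denominator has winding number $0$. This contradicts the argument principle.
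\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let first $n=2$. Fix a line $\ell$ meeting $D'$, in coordinates where it is not vertical. We claim that $G=0$ on $\ell\cap W$. By \eqref{e-G} the holomorphic sections $B=\p_{\bar\tau}G$ and $A=\bar z_1B-G$ do not depend on the choice of $q\in\ell\cap D'$, and
\[
E=A-\bar q_1B .
\]
If $B\equiv0$, then $G$ is holomorphic with zero boundary values and the claim holds. Suppose that $B\not\equiv0$. By Proposition \ref{zeros} and \eqref{e-EB}, $A$ and $B$ are linearly dependent, so $A=SB$ for a meromorphic function $S$ on $\ell\cap W$. Moreover $E=0$ implies $B=0$, for every choice of $q$. Therefore the preimage under $S$ of the open set $\{\bar q_1:\ q\in\ell\cap D'\}$ lies in the discrete zero set of $B$. Being open, it is empty.

Now fix $q$. The function $\sigma=1/(S-\bar q_1)$ is bounded and holomorphic, $E\not\equiv0$, and
\[
G=(\bar\tau\sigma-1)E .
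\]
At almost every boundary point $\sigma$ has a nontangential limit. Where this limit is not $1/\bar\tau$, the section $E$ has nontangential limit $0$, because $G\to0$. Since $F(\cdot,\ell)$ is continuous up to the boundary, we can apply the Luzin--Privalov theorem in charts of $Y$. It shows that these points form a set of measure zero. This contradicts Lemma \ref{annulus}, and the claim is proved.

Thus $F(z,\ell)=\tilde f(z)$ does not depend on $\ell$. The map $\tilde f$ is continuous on $\overline D\setminus\overline{D'}$ and equals $f$ on $\p D$. Near each point of $W$ it is holomorphic along the lines of two fixed directions, so it is holomorphic. By Ivashkovich's theorem \cite{I87}, a holomorphic map from a domain of $\C^n$ into a compact K\"ahler manifold without rational curves extends to the envelope of holomorphy. The envelope of $W$ is $D$, and this settles the case $n=2$.

Let $n\ge3$ and let $\Pi$ be a complex $2$-plane meeting $D'$. The slices $D'\cap\Pi\Subset D\cap\Pi$ are strongly convex, and the lines of $\Pi$ tangent to the first are tangent to $\p D'$. So $f$ extends holomorphically to $D\cap\Pi$, and in particular to the slice by every line meeting $D'$. For $z\in\overline D$ let $\tilde f(z)$ be the value at $z$ of the extension along such a line through $z$. Two such lines lie in a plane $\Pi$, so $\tilde f$ is well defined. It is continuous by Remark \ref{rado}. Near each point of $D$ it is holomorphic along the lines of $n$ independent directions, and hence it is holomorphic.
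\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By Theorems \ref{t1} and \ref{t2}, (1) implies (2) and (3). Clearly (3) implies (4). If (1) fails, Example \ref{ex} shows that (2) and (4) fail.
\end{proof}

\end{document}
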